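# Bounds on the edge of energy spreading in strongly nonlinear disordered lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** To decide whether power-law spreading in strongly nonlinear disordered lattices can be asymptotic, we derive rigorous bounds for chains of harmonic oscillators with random frequencies and purely anharmonic coupling. If the frequency distribution has a tail slightly heavier than exponential, the edge of a wave packet and all its moments almost surely grow more slowly than any power of time, at any energy. For power-law tails the edge stays below $\exp[C(\ln\ln t)^2]$. For uniformly distributed frequencies we bound the participation number by $\exp(C\sqrt{\ln t})$. This lowers the known exponent $3/4$ to $1/2$ and has the form of the slowing down seen numerically.

---

In a linear chain with random frequencies, Anderson localization [1] keeps the energy of a wave packet near its starting point forever. Nonlinearity lets the localized modes exchange energy, and simulations then show subdiffusive growth over many decades of time [2,3]. Theoretical estimates suggest instead that the growth is eventually slower than any power [4].

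Mathematically, one knows that special solutions stay localized for all times [5], and that general ones do so for long but finite times at weak coupling [6]. The second moment obeys a small power bound if the nonlinearity is weak and decays in space [7]. Arbitrary energies and times were reached by De Roeck, Giacomin, Hannani and Huveneers [8]. For quartic coupling and frequencies bounded away from $0$ and $\infty$, they proved that the largest local energy eventually stays above $\exp[-2(\ln t)^{3/4}]$. This limits the participation number. It does not limit how far the energy gets, because a concentrated excitation might travel without dispersing. Bounds on the second moment are described in [8] as probably out of reach of current methods.

In this letter we prove such bounds, for the edge and for all moments, when the frequency distribution has a sufficiently heavy tail. The nonlinearity is neither small nor decaying. We then improve the bound of [8] for the uniform distribution used in [3].

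The relation to be tested is the one-parameter scaling of Mulansky, Ahnert and Pikovsky [3]. It links the position $X$ of the edge to the density $w=E/X$, where $E$ is the total energy:

$$a(w)=-\frac{d\log\left(X^{-1}\,dt/dX\right)}{d\log w}.\tag{1}$$

A constant index means $X\sim t^{1/(2+a)}$. For quartic coupling, the data of [3] gave $a\approx-0.3-1.5\log_{10}w$ over two decades of density, which corresponds to $\ln t\sim\ln^2(1/w)$.

We consider the lattices of [3] with a harmonic local potential. After rescaling,

$$H=\sum_{k\in\mathbb Z}\left(\frac{p_k^2+\omega_k^2q_k^2}{2}+\frac{r_k^\lambda}{\lambda}\right),\qquad r_k=q_{k+1}-q_k.\tag{2}$$

Here $\lambda\ge4$ is even, and we put $m=\lambda-1$. The frequencies $\omega_k>0$ are independent and identically distributed. The initial state has finite support and energy $E>0$. The local energies and currents are

$$E_k=\frac{p_k^2+\omega_k^2q_k^2}{2}+\frac{r_{k-1}^\lambda+r_k^\lambda}{2\lambda},\qquad \mathcal J_k=-\frac{p_k+p_{k+1}}2\,r_k^m,$$

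and they satisfy $\dot E_k=\mathcal J_{k-1}-\mathcal J_k$.

The solution is unique and global in the space where $q_k$, $\omega_kq_k$ and $p_k$ are square summable. Indeed, the linear part generates a continuous group there, the coupling is locally Lipschitz, and energy conservation prevents blow-up. Energy balances over half-lines follow by summation, since $\mathcal J_k\to0$ boundedly as $|k|\to\infty$.

We define the edge $X(t)$ as the smallest $L$ such that

$$\sum_{|k|>L}E_k(s)\le\frac1t\qquad\text{for all }0\le s\le t .$$

It is nondecreasing. For large $t$ it dominates the edge defined in [3] by a fixed excitation threshold, however small that threshold is. The moments are $\mu_\nu(t)=\sum_k|k|^\nu E_k(t)$. The tail of the disorder is described by $\psi(s)=-\ln\mathbb P(\omega_k\ge s)$.

**Theorem 1.** *Suppose $\psi(s)=o(s/\ln s)$ as $s\to\infty$. Then almost surely, for every finitely supported initial state and every $\nu>0$,*

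$$X(t)\le t^{o(1)},\qquad \mu_\nu(t)\le E\,X(t)^\nu+o(1)\qquad(t\to\infty).\tag{3}$$

*Moreover, for all large $t$,*

$$\ln X(t)\le\begin{cases}C(\ln t)^\gamma(\ln\ln t)^2&\text{if }\psi(s)\asymp s^\gamma,\ 0<\gamma<1,\\[2pt] C(\ln\ln t)^2&\text{if }\psi(s)\asymp\ln s,\end{cases}\tag{4}$$

*where $C$ depends only on $\lambda$ and the distribution.*

Thus no finite constant index $a$ can describe the edge asymptotically. The theorem covers distributions with all moments finite, such as the log-normal one. It covers oscillators whose periods are uniform on $(0,1)$. It also covers the disorder of [3] once an arbitrarily small fraction of the sites draws its frequency from a Pareto law.

The proof uses rare barriers, a classical device in one dimension [9] that has given power-law bounds for interacting chains [10]. Our barrier combines two effects. A stiff oscillator is excited by slow motion only exponentially weakly [11,12]. As long as it is unexcited, it follows its neighbour with an amplitude of order the $m$-th power of the neighbour's amplitude, which is the origin of the superexponential tails in these lattices [5,13]. The new step is to carry out the averaging scheme of [11] in a norm that encodes these tails. It shows that only about $\ln\ln T$ sites of frequency about $\ln T$ suffice to stop the energy for a time $T$.

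For an integer $\ell$, set

$$n=3m^{\ell-1},\qquad T_\ell=2^{n/15}.$$

Put also $R=\sqrt{2E}+(\lambda E)^{1/\lambda}$.

**Lemma.** *Let $\ell\ge\ell_0(\lambda)$ and $(R+4)^m\le K\le T_\ell$. Suppose that*

$$\omega_k\le K\quad(-n\le k\le0),\qquad \omega_j\ge\Omega:=3000\,nK\quad(1\le j\le\ell),\tag{5}$$

*and that $q_k(0)=p_k(0)=0$ for all $k\ge-n$. Then $\sum_{k>\ell}E_k(t)\le 1/(2T_\ell)$ for $0\le t\le T_\ell$.*

No nonresonance condition is imposed. Apart from the total energy, nothing is assumed about the motion to the left of the block.

*Proof.* We first choose coordinates. Let $u=(q_k,p_k)_{-n\le k\le0}$. On the stiff sites $1\le j\le\ell$ put

$$\xi_j=\frac{\omega_jq_j+\mathrm ip_j}{\sqrt{2\omega_j}},\qquad \eta_j=\frac{\omega_jq_j-\mathrm ip_j}{\sqrt{2\omega_j}}.\tag{6}$$

We treat $z=(u,\xi,\eta)$ as a complex vector. Real states have real $u$ and $\eta=\bar\xi$. The Hamiltonian vector field $Y_f$ of a function $f$ has stiff components $-\mathrm i\partial_{\eta_j}f$ and $\mathrm i\partial_{\xi_j}f$. We write $\{f,g\}=df(Y_g)$.

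The motion of the block is generated by

$$h+G+g_-(t)\,q_{-n}-g_+(t)\,q_\ell,\tag{7}$$

where

$$h=\sum_{j=1}^\ell\omega_j\xi_j\eta_j,\qquad G=\sum_{k=-n}^0\frac{p_k^2+\omega_k^2q_k^2}2+\sum_{k=-n}^{\ell-1}\frac{r_k^\lambda}\lambda .$$

The forces $g_-=r_{-n-1}^m$ and $g_+=r_\ell^m$ are evaluated along the true solution.

Introduce the weights $\rho_1=1/2$, $\rho_{j+1}=\rho_j^m$. The last one is $\rho:=\rho_\ell=2^{-n/3}$, so that $T_\ell=\rho^{-1/5}$. Define

$$\|z\|=\max_{k\le0,\ j\ge1}\left\{|q_k|,\ \frac{|p_k|}K,\ \frac{|\xi_j|}{\rho_j},\ \frac{|\eta_j|}{\rho_j}\right\}.$$

Let $\mathcal R$ be the convex set of real points $(u,0,0)$ for which $|q_0|$, all $|p_k|$ and $|\omega_kq_k|$, and all $|r_k|$ with $-n\le k<0$ are at most $R$. By energy conservation and $|q_0|\le|r_0|+|q_1|$, the true solution satisfies $(u(t),0,0)\in\mathcal R$ at all times. Let $D_s$ be the open complex $s$-neighbourhood of $\mathcal R$, and put

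$$|f|_s=\sup_{D_s}\|Y_f\|.$$

On $D_2$ we have $|q_j|\le2\rho_j$ and $|r_j|\le4\rho_j$ on the stiff sites, and $|r_k|\le R+4$ for $k\le0$. The components of $Y_G$ therefore obey

$$|\dot q_k|\le R+2K,\qquad |\dot p_k|\le K(R+2K)+2K,\qquad |\dot\xi_1|\le K,$$

$$|\dot\xi_j|\le4^m\rho_{j-1}^m\le K\rho_j\qquad(j\ge2),$$

and likewise for $\eta$. Hence

$$|G|_2\le B:=3K,\tag{8}$$

uniformly in $\ell$. This is where the absence of linear coupling is used.

Next we remove the terms that contain only $\xi$'s or only $\eta$'s among the stiff variables. For $f$ analytic on $D_s$, put

$$f^+=f(u,\xi,0)-f(u,0,0),\qquad f^-=f(u,0,\eta)-f(u,0,0),$$

and $\Pi f=f^++f^-$. Then $\Pi^2=\Pi$ and $|f^\pm|_s\le2|f|_s$. Define

$$\chi=\mathrm i\int_0^\infty\left[f^+(u,e^{-\tau\omega}\xi)-f^-(u,e^{-\tau\omega}\eta)\right]d\tau,\tag{9}$$

where $(e^{-\tau\omega}\xi)_j=e^{-\tau\omega_j}\xi_j$. Checking on monomials gives $\{h,\chi\}=-\Pi f$, and $\chi$ is real if $f$ is.

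The $u$-components of $Y_{f^\pm}$ vanish at $\xi=\eta=0$, so by the Schwarz lemma they gain a factor $e^{-\tau\Omega}$ in (9). The stiff components gain $e^{-\tau\omega_j}$ by the chain rule. Thus

$$|\chi|_s\le4|f|_s/\Omega.\tag{10}$$

Let $s_i=2-i/n$ and $\varepsilon_i=2^{-i}B$. We construct Hamiltonians $H_i=h+Z_i+f_i$, $0\le i\le n$, such that

$$\Pi Z_i=0,\qquad |Z_i|_{s_i}\le10(B-\varepsilon_i),\qquad |f_i|_{s_i}\le\varepsilon_i.\tag{11}$$

Start with $Z_0=0$ and $f_0=G$. Given $H_i$, obtain $\chi_i$ from $f_i$ by (9), and let $\phi_i^\tau$ be its flow. Then $H_{i+1}=H_i\circ\phi_i^1$ has the required form, with $Z_{i+1}=Z_i+f_i-\Pi f_i$ and

$$f_{i+1}=\int_0^1\{Z_i+f_i-(1-\tau)\Pi f_i,\ \chi_i\}\circ\phi_i^\tau\,d\tau.\tag{12}$$

The conditions on $Z_{i+1}$ follow from $|f_i-\Pi f_i|_{s_i}\le5\varepsilon_i$.

To bound $f_{i+1}$, put $\sigma=1/(3n)$. By (10),

$$|\chi_i|_{s_i}\le\frac{2^{-i}}{250\,n}\le\frac\sigma2.$$

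So for $|\tau|\le1$ the flow maps $D_{s_i-2\sigma}$ into $D_{s_i-\sigma}$. Cauchy's estimate gives $\|D\phi_i^\tau-1\|\le1/2$ on $D_{s_{i+1}}$. Since $Y_{g\circ\phi}=(D\phi)^{-1}Y_g\circ\phi$, composition with the flow costs at most a factor $2$. Cauchy's estimate also gives

$$|\{f,g\}|_{s-\sigma}\le\frac2\sigma\,|f|_s\,|g|_s.$$

The first entry of the bracket in (12) has norm at most $10B$. Therefore

$$|f_{i+1}|_{s_{i+1}}\le2\cdot6n\cdot10B\cdot\frac{4\varepsilon_i}{\Omega}\le\frac{\varepsilon_i}2,$$

which proves (11).

The resulting canonical map $\Phi=\phi_0^1\circ\dots\circ\phi_{n-1}^1$ takes $D_1$ into $D_2$ and moves points by less than $1/100$. Composing the backward flows defines $\Phi^{-1}$ on $D_{1/2}$, with the same bound. Since $Y_G(0)=0$, induction gives $Y_{\chi_i}(0)=0$, so $\Phi^{-1}(0)=0$.

The map is also local: $\chi_i$ depends only on the sites $k\ge-i$. Indeed, suppose this holds for the earlier generators. Then $H_i$ consists of the terms of $G$ that live on the sites $k\le-i$, plus a function of the sites $k\ge-i$. The former are annihilated by $\Pi$, and $\Pi f_i=\Pi H_i$, which gives the claim for $\chi_i$. In particular, $q_{-n}\circ\Phi=q_{-n}$.

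We now follow the true solution. While $z(t)\in D_{1/2}$, the point $z'=\Phi^{-1}(z)$ moves under the Hamiltonian

$$h+Z_n+f_n+g_-q_{-n}-g_+Q,\qquad Q=q_\ell\circ\Phi .$$

Let $I^2=\sum_j|\xi_j'|^2$. For the lattice beyond the barrier, define

$$F=\frac{q_{\ell+1}^\lambda}\lambda+\sum_{k>\ell}\left(\frac{p_k^2+\omega_k^2q_k^2}2+\frac{r_k^\lambda}\lambda\right).$$

It satisfies $\dot F=p_{\ell+1}(q_{\ell+1}^m-r_\ell^m)$. Initially $z=z'=0$ and $F=0$. Consider the maximal interval $[0,t_*]\subset[0,T_\ell]$ on which

$$\max_j\frac{|\xi_j|}{\rho_j}\le\frac14,\qquad I\le\rho^{5/2},\qquad F\le\frac{\rho^\lambda}\lambda.\tag{13}$$

On this interval $|q_\ell|,|q_{\ell+1}|\le\rho$, so $|g_+|\le(2\rho)^m\le K\rho^3$. Also

$$\theta:=\max_j|\xi'_j|/\rho_j\le I/\rho\le\rho^{3/2}.$$

The function $I^2$ generates a common rotation of the stiff phases, so it commutes with $h$ and $q_{-n}$. It also commutes with the part of $Z_n$ of degree at most two in the stiff variables. The reason is that, by $\Pi Z_n=0$, this part contains only degree-zero terms and products $\xi_j\eta_{j'}$. Three contributions to $\dot\xi_j'$ remain.

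1. The rest of $Z_n$ contributes the terms of degree $d\ge2$ of a function bounded by $10B\rho_j$ on $D_1$. By Cauchy's estimate, their sum is at most $10B\rho_j\sum_{d\ge2}\theta^d\le20B\rho^3\rho_j$.
2. The remainder $f_n$ contributes at most $2^{-n}B\rho_j=B\rho^3\rho_j$.
3. Since $|Q|\le2\rho$ on $D_1$, Cauchy's estimate bounds the contribution of $g_+Q$ by $4|g_+|\rho/\rho_j$.

We have $\sum_j\rho_j^2\le1$ and $\sum_j(\rho/\rho_j)^2\le16/15$. The Cauchy–Schwarz inequality then gives $|d(I^2)/dt|\le2I\cdot68K\rho^3$. Using $K\le T_\ell$, we obtain

$$I\le68KT_\ell\,\rho^3\le68\rho^{13/5}.$$

Moreover,

$$|\dot F|\le\sqrt{2F}\,(2^m+1)\rho^m\le2^{m+1}\rho^{\lambda+1},$$

so $F\le2^{m+1}\rho^{\lambda+4/5}$. Finally, $z=\Phi(z')$ gives $|\xi_j|/\rho_j\le\theta+1/100$.

For $\ell\ge\ell_0(\lambda)$, all three inequalities in (13) are therefore strict at $t_*$. Hence $t_*=T_\ell$, and up to this time

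$$\sum_{k>\ell}E_k\le F+\frac{r_\ell^\lambda}{2\lambda}\le2^\lambda\rho^\lambda\le\frac1{2T_\ell}.\qquad\blacksquare$$

*Proof of Theorem 1.* It remains to find barriers in the random lattice. A given block of $n+1+\ell\le2n$ sites satisfies (5) with probability

$$\mathsf p=\mathbb P(\omega_k\le K)^{n+1}\,e^{-\ell\psi(3000nK)}.$$

Take $\lceil2n/\mathsf p\rceil$ disjoint blocks in $[n,7n^2/\mathsf p]$. The probability that none satisfies (5) is at most $e^{-2n}$, which is summable in $\ell$. The same holds for mirrored blocks on the negative half-line.

By the Borel–Cantelli lemma, for any prescribed sequence $K=K_\ell$, both barriers almost surely exist for all large $\ell$. They eventually lie outside the initial support. Whenever $(R+4)^m\le K\le T_\ell$, the Lemma then gives

$$\ln X(T_\ell)\le\ln(7n^2)-(n+1)\ln\mathbb P(\omega_k\le K)+\ell\,\psi(3000nK).\tag{14}$$

For $T_{\ell-1}<t\le T_\ell$ we have $X(t)\le X(T_\ell)$, $n\le15m\log_2t$ and $\ell\le1+\ln n$.

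First let $K$ be a fixed large integer. The last term of (14) is $o(n)$ by hypothesis, so

$$\limsup_{t\to\infty}\frac{\ln X(t)}{\ln t}\le-\frac{15m}{\ln2}\,\ln\mathbb P(\omega_k\le K).$$

Letting $K\to\infty$ proves $X(t)\le t^{o(1)}$.

For (4), take $K=C'(\ln n)^{1/\gamma}$ in the first case and $K=n^{C'}$ in the second, with $C'$ so large that $\mathbb P(\omega_k>K)\le1/n$. These choices are admissible for every $E$ once $\ell$ is large. The middle term of (14) is then bounded. The last term is $O(n^\gamma\ln^2n)$ in the first case and $O(\ln^2n)$ in the second.

For the moments, note that the sites with $X(2^it)<|k|\le X(2^{i+1}t)$ carry energy at most $(2^it)^{-1}$ at time $t$. Hence

$$\mu_\nu(t)\le EX(t)^\nu+\sum_{i\ge0}\frac{X(2^{i+1}t)^\nu}{2^it}.$$

The sum tends to zero because $X(s)^\nu\le\sqrt s$ for large $s$. $\blacksquare$

We turn to the disorder of [3], where arbitrarily stiff sites do not exist. Here we control the peak $M=\max_kE_k$ and the participation number $P=E^2/\sum_kE_k^2\le E^2/M^2$.

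**Theorem 2.** *Let $\omega_k$ be uniform on $(0,1)$. There is $C=C(\lambda)$ such that almost surely, for every nonzero finitely supported initial state and all large $t$,*

$$M(t)\ge e^{-C\sqrt{\ln t}},\qquad P(t)\le e^{C\sqrt{\ln t}}.\tag{15}$$

The expansion of the current and the stopping-time argument below are those of [8]. The exponent improves because we count distinct small denominators rather than terms of the expansion, and need only one good block on each side of the peak. Selecting these blocks also removes the need for a lower bound on the frequencies.

*Proof.* Now let $n$ be any large integer. Call a block $[x-n,x+n+1]$ good if all its frequencies lie in $[1/2,1]$ and

$$|\alpha\cdot\omega|\ge e^{-C_1n}$$

for every nonzero integer vector $\alpha$ on the block with $|\alpha|_1\le\lambda n$. There are at most $2^{\lambda n+4n+4}$ such vectors. Each violates the inequality with probability at most $2e^{-C_1n}$. For large $C_1(\lambda)$, a block is therefore good with probability at least $2^{-2n-3}$.

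On a good block, use the variables (6) at every site. Split (2) into its harmonic part $H^{\rm har}$ and the coupling $V$. Starting from $\mathcal J^{(0)}=\mathcal J_x$, define for $0\le i<n$

$$\{U_i,H^{\rm har}\}=\mathcal J^{(i)},\qquad \mathcal J^{(i+1)}=-\{U_i,V\}.$$

Inductively, $\mathcal J^{(i)}$ is a homogeneous polynomial of degree $\lambda+i(\lambda-2)\ge2i+4$ on the sites $[x-i,x+i+1]$. It is odd under $p\to-p$, which exchanges $\xi$ and $\eta$. It therefore contains no monomial $\xi^\alpha\eta^\alpha$, and $U_i$ is obtained by dividing the coefficient of $\xi^\alpha\eta^{\alpha'}$ by $-\mathrm i(\alpha-\alpha')\cdot\omega$. Then $U_i$ is even and $\mathcal J^{(i+1)}$ is odd, which continues the induction. Summing over $i$,

$$\mathcal J_x=\frac d{dt}\sum_{i<n}U_i+\mathcal J^{(n)}.\tag{16}$$

Measure a polynomial by the sum of the moduli of its coefficients. Each division multiplies this norm by at most $e^{C_1n}$, and each bracket with $V$ by at most a constant times $n$. So, with $A=e^{C_2n}$ and large $C_2(\lambda)$, the norms of $U_i$ and $\mathcal J^{(i)}$ are at most $A^{i+1}$.

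Put $w=A^{-2}/2$. If $E_k\le w$ on the block, then $|\xi_k|\le1/A$ there. Hence $\sum_i|U_i|\le2A^{-3}$ and $|\mathcal J^{(n)}|\le A^{-n-3}$. If this persists during a time interval of length at most $A^n$, then by (16) the net energy crossing the central bond is at most

$$5A^{-3}\le w/4.\tag{17}$$

An interval of $5^n$ sites contains no good block with probability at most $\exp(-2^{-2n-3}\lfloor5^n/(2n+2)\rfloor)$. By the Borel–Cantelli lemma, almost surely and for all large $n$, every such interval within $|k|\le2A^{2n}$ contains a good block.

Given a large $t$, take the smallest $n$ with $A^n=e^{C_2n^2}\ge t$. Then $n=O(\sqrt{\ln t})$ and $w<M(0)$. If $M(t)\ge w$, we are done. Otherwise, let $t_0<t$ be the last time at which $M=w$, attained at a site $k_0$.

The energy bounds $\sum_k|\mathcal J_k|$, so $\mu_1$ grows at most linearly in time. Since $|k_0|w\le\mu_1(t_0)$, we get $|k_0|\le A^{2n}$ for large $n$. There is thus a good block within $5^n$ sites on each side of $k_0$.

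During $[t_0,t]$ all local energies are at most $w$. By (17), energy at least $w/2$ remains between the two central bonds. Consequently,

$$M(t)\ge\frac{w}{2(2\cdot5^n+1)}\ge e^{-O(n)},$$

which gives (15). $\blacksquare$

Equivalently, diluting a packet to a small mean density $w=E/P$ takes a time at least $\exp[c\ln^2(1/w)]$. The parabolic law fitted in [3] thus holds as a rigorous inequality down to arbitrarily low densities, with an unspecified coefficient and with the width measured by $P$.

In conclusion, for frequency distributions with $\psi(s)=o(s/\ln s)$, the edge and all moments of a wave packet in the lattice (2) grow more slowly than any power of time. This holds almost surely and at every energy. To our knowledge, it is the first such bound for a stationary disordered chain with nondecaying nonlinearity, and it excludes travelling concentrations of energy as a source of power-law growth in these lattices. For the uniform distribution, the participation number is at most $\exp(C\sqrt{\ln t})$.

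Both results are upper bounds, and we do not claim that they are sharp. Theorem 1 does not cover bounded or Gaussian frequencies. For the uniform distribution, a bound slower than every power on the edge itself therefore remains open, as does the exponent $1/3$ in place of $1/2$ suggested by [4]. Lattices with linear coupling, where (8) fails, and lattices with a purely anharmonic local potential also require other ideas.

---

[1] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).

[2] A. S. Pikovsky and D. L. Shepelyansky, Phys. Rev. Lett. **100**, 094101 (2008); S. Flach, D. O. Krimer, and Ch. Skokos, Phys. Rev. Lett. **102**, 024101 (2009).

[3] M. Mulansky, K. Ahnert, and A. Pikovsky, Phys. Rev. E **83**, 026205 (2011).

[4] D. M. Basko, Ann. Phys. **326**, 1577 (2011).

[5] J. Fröhlich, T. Spencer, and C. E. Wayne, J. Stat. Phys. **42**, 247 (1986).

[6] W.-M. Wang and Z. Zhang, J. Stat. Phys. **134**, 953 (2009); L. Mi, Y. Sun, P. Wang, and J. Zhao, arXiv:2612.26818.

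[7] J. Bourgain and W.-M. Wang, Ann. of Math. Stud. **163**, 21 (2007).

[8] W. De Roeck, L. Giacomin, A. Hannani, and F. Huveneers, arXiv:2502.02344.

[9] B. Simon and T. Spencer, Commun. Math. Phys. **125**, 113 (1989).

[10] W. De Roeck, F. Huveneers, and S. Olla, arXiv:1909.07322; C. L. Baldwin, arXiv:2409.17242.

[11] A. I. Neishtadt, J. Appl. Math. Mech. **48**, 133 (1984); G. Benettin, L. Galgani, and A. Giorgilli, Commun. Math. Phys. **113**, 87 (1987).

[12] For several fast oscillators without nonresonance conditions, see K. U. Kristiansen and C. Wulff, arXiv:1208.4219, and D. Bambusi, A. Giorgilli, S. Paleari, and T. Penati, arXiv:1402.0076.

[13] K. Ahnert and A. Pikovsky, Phys. Rev. E **79**, 026209 (2009).
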